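# Blow-up of the critical norm for the focusing intercritical NLS without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solution of the focusing mass-supercritical, energy-subcritical nonlinear Schrödinger equation cannot blow up while its scale-invariant Lebesgue or Sobolev norm stays bounded. The result holds in every dimension and for every power in this range, and it comes with a logarithmic lower bound. It was previously known for radial solutions, by a theorem of Merle and Raphaël. The main tool is a virial identity whose weight is the logarithm of the heat-smoothed mass density.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u+|u|^pu=0\quad\text{on }\mathbb R^d,\qquad d\ge1,\qquad 0<s:=\frac d2-\frac2p<1. \tag{1.1}$$
Put $q=dp/2$, so that $2<q<p+2$. The scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the norms of $\dot H^s\subset L^q$. The basic example is the cubic equation on $\mathbb R^3$, where these spaces are $\dot H^{1/2}\subset L^3$.

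The *critical norm problem* asks whether a solution can blow up while these norms stay bounded. It is the analogue for (1.1) of the question answered for Navier–Stokes by Escauriaza, Seregin and Šverák [ESS].

### Previous results

Merle and Raphaël [MR] proved that a **radial** solution in $\dot H^s\cap\dot H^1$ that blows up at time $T_*<\infty$ satisfies $\|u(t)\|_q\ge|\log(T_*-t)|^\gamma$ near $T_*$, for some $\gamma>0$. Their theorem covers $d\ge3$, and $d=2$ with $p<4$.

Without symmetry, Guo [G] showed that a blow-up solution bounded in $\dot H^s$, if one exists, must concentrate a fixed amount of critical norm. Cardoso and Farah [CF] removed the radial assumption for the inhomogeneous equation, in which the nonlinearity carries a decaying factor $|x|^{-b}$. They point out that the non-radial problem for (1.1) is open.

Recently Yang [Y] and Liu–Yang [LY] proved finite-time blow-up for non-radial $H^1$ data of negative energy when $d\ge2$ and $s\le1/2$. Their theorems concern the occurrence of blow-up, not the critical norm. Their bounds depend on the total mass, which diverges when one rescales at a singularity.

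To my knowledge, the non-radial critical norm problem was open for every pair $(d,p)$ in (1.1).

### New results

By a *solution* on $[0,T]$ we mean a function $u\in C([0,T];L^q\cap\dot H^1)$ that satisfies Duhamel's formula, has $\nabla u\in L^{r_0}_tL^{p+2}_x$ with $r_0=4(p+2)/(dp)$, and conserves the energy
$$E=\tfrac12\|\nabla u\|_2^2-\tfrac1{p+2}\|u\|_{p+2}^{p+2}.$$
For data in $H^1$, or more generally in $\dot H^s\cap\dot H^1$, the standard local theory [C, CW, MR] gives such a solution on compact subintervals of a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|\nabla u(t)\|_2\to\infty$ as $t\to T_*$.

We norm weak $L^q$ by
$$\|v\|_{q,\infty}=\sup_{0<|\Omega|<\infty}|\Omega|^{\frac1q-\frac12}\|v\|_{L^2(\Omega)}\le\|v\|_q.$$

**Theorem 1.1.** There is $\alpha=\alpha(d,p)$ with the following property. Let $u$ be a solution of (1.1) on $[0,T]$, and let $M=2+\sup_{[0,T]}\|u(t)\|_{q,\infty}$. Then
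$$\|\nabla u(T)\|_2\le M^\alpha\exp\big(M^\alpha\|u(T)\|_q^q\big)\,\|\nabla u(0)\|_2.$$

The bound depends neither on $T$ nor on the mass.

**Corollary 1.2.** Let $u$ be the maximal solution with data in $\dot H^s\cap\dot H^1$.

1. If $u$ is bounded in $L^q$ on $[0,T_*)$, in particular if it is bounded in $\dot H^s$, then $T_*=\infty$ and $\sup_{t\ge0}\|\nabla u(t)\|_2<\infty$.
2. There is $\gamma=\gamma(d,p)>0$ such that, if $T_*<\infty$, then for all $t$ near $T_*$,
$$\sup_{0\le t'\le t}\|u(t')\|_q\ge|\log(T_*-t)|^\gamma.$$
3. If $T_*<\infty$ and $u$ is bounded in $L^{q,\infty}$, then for all $t$ near $T_*$,
$$\int_t^{T_*}\|\nabla u(t')\|_2\,dt'\le C_u(T_*-t)^{\frac{1+s}2},\qquad \|u(t)\|_q\ge c_u|\log(T_*-t)|^{1/q}.$$

The corollary includes the cases $d=1$, and $d=2$ with $p\ge4$, which [MR] left open even for radial data. Both rates in part 3 are those of a self-similar singularity.

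Part 2 bounds the running supremum, whereas [MR] bound the norm of a radial solution at every time near $T_*$. Outside the setting of part 3, I do not prove that $\liminf_{t\to T_*}\|u(t)\|_q=\infty$.

### Method

The strategy comes from Killip, Masaki, Murphy and Visan [KMMV], who proved that critical weighted bounds imply scattering for the mass-subcritical equation. They argue in two steps. First, the critical bound forces a counterexample to be self-similar. Second, self-similarity is incompatible with conservation of mass, because mass is not scale-invariant. Propositions 5.1 and 5.2 below are quantitative versions of these two steps.

In [KMMV] the first step uses concentration compactness and the decay built into their norm. No such decay is available here, and a non-radial solution may have many moving concentration points. We use instead the virial weight
$$a=-2\tau\log\big(\beta+e^{\tau\Delta}|u|^2\big),$$
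which needs no centre. Its Hessian is at most the identity. At a concentration point, the average of $\Delta a$ over $\log\tau$ is at least $d$ minus the growth exponent of the local mass. The critical bound makes that exponent at most $2s$. At zero energy, $d-2s$ is exactly the borderline value for the sign of the virial. A strict gain remains because a concentrated solution has kinetic energy in every direction.

Several ingredients have precedents. The Hessian bound is the Li–Yau–Hamilton inequality [LiYau, H]. Mass-dependent Morawetz weights, averaging over scales and time-dependent radii appear in [CKSTT, D, SZ]. A different mass-adapted multiplier, followed by the same Riccati argument, is used in [Y, LY]. The final count of scales follows [MR]; see also [T].

## 2. Preliminaries

Fix a nonzero solution $u$ on $[0,T]$ and let $M$ be as in Theorem 1.1. Constants $C,c>0$ and implicit constants depend only on $d$ and $p$. Since $M\ge2$, they can be absorbed into powers of $M$.

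We write $F_\tau=e^{\tau\Delta}F=G_\tau*F$, where $G_\tau$ is the heat kernel. For symmetric matrices, $\Gamma:S=\operatorname{tr}(\Gamma S)$ and $\Gamma(v,w)=v\cdot\Gamma w$, and $|\Gamma|$ is the operator norm.

Define
$$\rho=|u|^2,\qquad j=2\operatorname{Im}(\bar u\nabla u),\qquad S=4\operatorname{Re}(\nabla\bar u\otimes\nabla u),\qquad \Pi=\tfrac{2p}{p+2}|u|^{p+2}.$$
The standard local conservation laws
$$\partial_t\rho+\operatorname{div}j=0,\qquad \partial_tj+\operatorname{div}S=\nabla\Pi+\nabla\Delta\rho \tag{2.1}$$
hold in distributions. They follow by mollifying the equation, since $|u|^pu\in L^\infty_tL_x^{(p+2)'}$ and $\nabla u\in L_t^{r_0}L_x^{p+2}$.

Put $g(t)=\|\nabla u(t)\|_2^2$ and $P(t)=\int\Pi$. As $4/p=d-2s$,
$$P=pg-2pE,\qquad \int(\operatorname{tr}S-d\,\Pi)=8E-2sP. \tag{2.2}$$
Since $\nabla\rho+ij=2\bar u\nabla u$, Cauchy–Schwarz gives the matrix inequality
$$j_\sigma\otimes j_\sigma+\nabla\rho_\sigma\otimes\nabla\rho_\sigma\le\rho_\sigma S_\sigma\qquad(\sigma>0). \tag{2.3}$$

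**Lemma 2.1 (length scale).** There is $\lambda:[0,T]\to(0,\infty)$ such that $\lambda^2$ is $1$-Lipschitz and $\lambda^{2s-2}\sim g+|E|$.

*Proof.* Let $\mathcal N=g+|E|$. Suppose that $\mathcal N(t)\le1$ and let $I$ be an interval containing $t$. Let $X$ be the norm of $\nabla u$ in $L^\infty L^2\cap L^{r_0}L^{p+2}$ over $I$. Conservation of energy gives $\|u\|_{p+2}^{p+2}\lesssim1+X^2$ on $I$. By the Strichartz and Hölder inequalities,
$$X\lesssim1+|I|^{1-2/r_0}(1+X^2)^{p/(p+2)}X.$$
Since $r_0>2$, a continuity argument gives $X\lesssim1$ if $|I|\le c$. By scaling, $\mathcal N$ never vanishes, and
$$\mathcal N(t')\lesssim\mathcal N(t)\quad\text{whenever }|t'-t|\le c\,\mathcal N(t)^{-1/(1-s)}. \tag{2.4}$$
Hence $\lambda(t)^2=\min_{t'}\big(\mathcal N(t')^{-1/(1-s)}+|t-t'|\big)$ has both properties. ∎

Set $R_*=c_*\lambda(0)$ with $c_*\in(0,1)$ a small constant. Since $|E|\lesssim\lambda(0)^{2s-2}$ and $s<1$,
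$$g\sim P\sim\lambda^{2s-2}\quad\text{and}\quad|E|\log\frac{R^2}{\lambda^2}\lesssim g\qquad\text{whenever }\lambda(t)\le R\le R_*. \tag{2.5}$$

**Lemma 2.2 (concentration).** Suppose $\|v\|_{q,\infty}\le M$ and $\|\nabla v\|_2\lesssim1$. Put $m(x)=\int_{B(x,1)}|v|$, and let $0<\kappa\le1$.

(a) We have $\int|v|^{p+2}\le M^C$, and $\int_{\{m\le\kappa\}}|v|^{p+2}\lesssim M^q\kappa^\nu$ for some $\nu=\nu(d,p)>0$.

(b) There is $r_\kappa\sim(M/\kappa)^q$ such that, if $m(x_0)>\kappa$, then for every unit vector $e$,
$$\int_{B(x_0,r_\kappa)}|e\cdot\nabla v|^2\gtrsim\kappa^2/r_\kappa.$$

*Proof.* Both parts use the bound $\int_\Omega|v|\le M|\Omega|^{1-1/q}$.

(a) Tile $\mathbb R^d$ by cubes $Q$ of diameter $1$ and put $m_Q=\int_Q|v|$. Then $\#\{Q:m_Q>r\}\lesssim(M/r)^q$. The Gagliardo–Nirenberg inequality on $Q$ reads
$$\int_Q|v|^{p+2}\lesssim m_Q^{p+2-\mu}\|\nabla v\|_{L^2(Q)}^\mu+m_Q^{p+2},\qquad\mu=\frac{2d(p+1)}{d+2}\in(2,p+2).$$
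So for any $r>0$, the cubes with $m_Q\le r$ contribute at most $C(r^{p+2-\mu}+M^qr^{p+2-q})$. Taking $r=CM$ includes all cubes. Taking $r=\kappa$ includes all cubes that meet $\{m\le\kappa\}$.

(b) The balls $B(x_0+2ie,1)$, $1\le i\le n$, are disjoint, so $\min_i m(x_0+2ie)\lesssim Mn^{-1/q}$. This minimum is at most $\kappa/2$ for a suitable integer $n\sim(M/\kappa)^q$. Therefore
$$\frac\kappa2\le\int_0^{2n}\int_{B(x_0+re,1)}|e\cdot\nabla v|\,dx\,dr\lesssim n^{1/2}\|e\cdot\nabla v\|_{L^2(B(x_0,3n))}.$$
Take $r_\kappa=3n$. ∎

We measure mass at scale $R$ by the scale-invariant quantity
$$\theta(t,R)=R^{2/p}\|\rho_{R^2}(t)\|_\infty^{1/2}.$$

**Lemma 2.3.**

(a) $\theta^2\le\varepsilon_0:=C_0M^2$ for some constant $C_0\ge1$. Also $\theta(t,R)\le K^s\theta(t,KR)$ for $K\ge1$.

(b) $|\theta(t_2,R)-\theta(t_1,R)|\lesssim R^{-1-s}\int_{t_1}^{t_2}g^{1/2}\,dt$ for $t_1\le t_2$.

(c) If $\lambda(t)\le R_*$, then $\theta(t,\lambda(t))\ge M^{-C}$.

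(d) $\int_0^\infty\theta(t,R)^q\,\frac{dR}R\lesssim\|u(t)\|_q^q$.

*Proof.* (a) Use $\int_{B(x,r)}\rho\lesssim M^2r^{2s}$ for the first claim and $G_{R^2}\le K^dG_{K^2R^2}$ for the second.

(b) By (2.1) and Cauchy–Schwarz,
$$|\partial_t\rho_\tau|\le2\rho_\tau^{1/2}\big\||\nabla G_\tau|^2/G_\tau\big\|_\infty^{1/2}g^{1/2}\lesssim\rho_\tau^{1/2}\tau^{-(d+2)/4}g^{1/2}.$$
Take $\tau=R^2$ and integrate the resulting bound on $\partial_t\rho_\tau^{1/2}$.

(c) Rescale so that $\lambda(t)=1$. Then $g\sim P\sim1$ by (2.5). Lemma 2.2(a) gives a point $x$ with $m(x)\ge M^{-C}$, and $\rho_1(x)\gtrsim m(x)^2$.

(d) Let $\rho^*$ be the symmetric decreasing rearrangement of $\rho$. Then $\theta(t,R)^2\le\int G_1(y)R^{4/p}\rho^*(Ry)\,dy$. The norm of $R^{4/p}\rho^*(Ry)$ in $L^{q/2}(dR/R)$ equals $c|y|^{-4/p}\|u\|_q^2$. Since $4/p<d$, Minkowski's inequality finishes the proof. ∎

## 3. A lemma on Gaussian averages

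Our virial identity has two error terms. One comes from the time dependence of the weight and the other from its bi-Laplacian. The following lemma controls both by the decrease of a quantity that is monotone under the heat flow.

Let $\varrho$ be smooth and bounded above and below by positive constants, with $\nabla\varrho\in L^2$. Fix $\tau>0$ and put
$$a=-2\tau\log\varrho_\tau,\qquad\Gamma=\mathrm{Id}-\nabla^2a.$$
For a real vector field $b\in L^2$, define
$$\mathcal K_b(\sigma)=\int\frac{|b_\sigma|^2}{\varrho_\sigma},\qquad\mathcal D_b=\mathcal K_b(0)-\mathcal K_b(2\tau),\qquad\mathcal W_b=\int\frac{\Gamma(b,b)}\varrho.$$

**Lemma 3.1.** The function $\mathcal K_b$ is nonincreasing, and
$$\Gamma\ge0,\qquad\operatorname{tr}\Gamma\lesssim1+\log\frac{\sup\varrho}{\inf\varrho},\qquad\Big|\int b\cdot\nabla a\Big|\lesssim\tau\big(\mathcal K_b(0)+\mathcal K_{\nabla\varrho}(0)\big). \tag{3.1}$$
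Suppose that either

(i) $b\in L^2$ is arbitrary and $X=2\tau\int b\cdot\nabla(\operatorname{div}b_\tau/\varrho_\tau)$, or

(ii) $b=\nabla\varrho$ and $X=\int b\cdot\nabla\Delta a$.

Then, for some $\eta=\eta(d)\in(0,1)$,
$$X\le(1-\eta)\mathcal W_b+C\mathcal D_b,\qquad|X|\lesssim\mathcal W_b+\mathcal K_b(0). \tag{3.2}$$

*Proof.* By dilation, assume $2\tau=1$. Write $v=b/\varrho$, $\mathcal K=\mathcal K_b(0)$, $\mathcal D=\mathcal D_b$ and $\mathcal W=\mathcal W_b$.

**Step 1: formulas.** Let $\mathbb E_x$ and $\operatorname{Cov}_x$ denote expectation and covariance in $y$ for the probability measure $G_{1/2}(x-y)\varrho(y)\,dy/\varrho_{1/2}(x)$. Differentiation gives
$$U:=\nabla\log\varrho_{1/2}=\mathbb E_x(y-x),\qquad\nabla_x\mathbb E_x\phi=\operatorname{Cov}_x(y,\phi),\qquad\Gamma=\operatorname{Cov}_x(y,y).$$
Thus $\Gamma\ge0$. By Jensen's inequality,
$$\operatorname{tr}\Gamma\le\mathbb E_x|y-x|^2\le4\log\mathbb E_xe^{|y-x|^2/4}\le4\log\big(2^{d/2}\sup\varrho/\inf\varrho\big).$$
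Also $\operatorname{div}b_{1/2}/\varrho_{1/2}=\mathbb E_x[(y-x)\cdot v(y)]$. The gradient of this function is
$$\mathcal Tv(x):=\operatorname{Cov}_x\big(y,(y-x)\cdot v(y)\big)-\mathbb E_xv.$$
On constant vectors, $\mathcal T$ acts as $\Gamma-\mathrm{Id}$.

**Step 2: local means.** Let $\bar v(z)=b_1(z)/\varrho_1(z)$. Expanding the square gives
$$\iint G_1(z-y)\varrho(y)|v(y)-\bar v(z)|^2\,dy\,dz=\mathcal D.$$
The same identity between any two heat times shows that $\mathcal K_b$ is nonincreasing.

For $x\in B(z,1)$ we have $\varrho_{1/2}(x)\gtrsim\int_{B(z,1)}\varrho$ and $\langle y-x\rangle^4G_{1/2}(x-y)\lesssim G_1(z-y)$. Hence, for every $z$ and every $\phi\ge0$,
$$\int_{B(z,1)}\varrho(x)\,\mathbb E_x\big[\langle y-x\rangle^4\phi(y)\big]\,dx\lesssim\int G_1(z-y)\varrho(y)\phi(y)\,dy. \tag{3.3}$$

Let $d\pi=|B(0,1)|^{-1}\mathbf 1_{|x-z|<1}\,\varrho(x)\,dx\,dz$. Its marginal in $x$ is $\varrho\,dx$. Below, $v,U,\Gamma$ are evaluated at $x$ unless indicated otherwise, and $\bar v$ is evaluated at $z$. Put
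$$w=v-\bar v,\qquad Z=\mathbb E_x\big[\langle y-x\rangle^2|v(y)-\bar v(z)|^2\big].$$
Since $(1+|\Gamma|)^2\le\mathbb E_x\langle y-x\rangle^4$, the identity for $\mathcal D$ and (3.3) give
$$\int(|w|^2+Z)\,d\pi\lesssim\mathcal D,\qquad\int(1+|\Gamma|)^2|\bar v|^2\,d\pi\lesssim\mathcal K. \tag{3.4}$$
Let $\mathcal W_0=\int\Gamma(\bar v,\bar v)\,d\pi$. Because $\Gamma(v,v)\ge\Gamma(\bar v,\bar v)+2\Gamma(w,\bar v)$, (3.4) yields
$$\mathcal W_0\le C_1\mathcal K,\qquad\mathcal W_0\le\mathcal W+C\sqrt{\mathcal K\mathcal D}, \tag{3.5}$$
where we take $C_1\ge1$. Next,
$$(\Gamma-\mathrm{Id})(v,\bar v)=\Gamma(\bar v,\bar v)-|v|^2+\Gamma(w,\bar v)+v\cdot w,$$
so by (3.4) again,
$$\int(\Gamma-\mathrm{Id})(v,\bar v)\,d\pi=\mathcal W_0-\mathcal K+O\big(\sqrt{\mathcal K\mathcal D}\big). \tag{3.6}$$

**Step 3: the main estimate.** We claim that in both cases
$$X=\mathcal W_0-\mathcal K+O\big(\sqrt{(\mathcal K+\mathcal W)\mathcal D}\big). \tag{3.7}$$

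In case (i), $X=\int v\cdot\mathcal Tv\,d\pi$. For fixed $z$, apply $\mathcal T$ to the function $y\mapsto v(y)-\bar v(z)$. Cauchy–Schwarz for the covariance gives
$$\big|v\cdot\mathcal Tv-(\Gamma-\mathrm{Id})(v,\bar v)\big|\le\big(\Gamma(v,v)^{1/2}+|v|\big)Z^{1/2}.$$
Now (3.7) follows from (3.4) and (3.6).

In case (ii), $U=\mathbb E_xv$ and $\nabla\Delta a=-\mathcal Tv+2(\Gamma-\mathrm{Id})U$. By case (i) and (3.6), it suffices to prove
$$\int\big|(\Gamma-\mathrm{Id})(v,U-\bar v)\big|\,d\pi\lesssim\sqrt{\mathcal K\mathcal D}.$$
Since $v=\bar v+w$ and $|U-\bar v|\le Z^{1/2}$, the integrand is at most
$$(1+|\Gamma|)\big(|\bar v|Z^{1/2}+|w||\bar v|+|w||U|\big).$$
In view of (3.4), it remains to show
$$\int(1+|\Gamma|)^2|U|^2\,d\pi\lesssim\mathcal K_{\nabla\varrho}(0). \tag{3.8}$$

Let $\mu_k=\mathbb E_x|y-x|^k$. Since $v=\nabla\log\varrho$, integration by parts in $y$ gives
$$\mu_3=(d+1)\mu_1+\mathbb E_x\big[|y-x|\,(y-x)\cdot v(y)\big].$$
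As $\mu_1\mu_2\le\mu_3$ and $|U|\le\mu_1$, it follows that
$$(\mu_2-d-1)|U|\le\mathbb E_x\big[|y-x|^2|v(y)|\big].$$
Also $|\Gamma|\le\mu_2$ and $|U|\le\mathbb E_x|v|$. Therefore $(1+|\Gamma|)|U|\lesssim\mathbb E_x[\langle y-x\rangle^2|v(y)|]$. Jensen's inequality and (3.3) now give (3.8), and (3.7) is proved.

The last bound in (3.1) follows from (3.8) and Cauchy–Schwarz, because $\nabla a=-U$.

**Step 4: conclusion.** Take $\eta=1/(4C_1)$. A convex combination of the two bounds in (3.5) gives
$$\mathcal W_0-\mathcal K\le(1-2\eta)\mathcal W-\tfrac12\mathcal K+C\sqrt{\mathcal K\mathcal D}.$$
Inserting this in (3.7) and using Young's inequality proves the first bound in (3.2). The second follows from (3.5), (3.7) and $\mathcal D\le\mathcal K$. ∎

## 4. The monotonicity formula

Fix $R\le R_*$, and work on a time interval on which $\lambda\le R$. Let $\beta>0$ and $0<\delta\le1/2$. For $\tau>0$, write $\sigma=\delta\tau$ and put
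$$a^\tau=-2\tau\log(\beta+\rho_{\sigma+\tau}),\qquad\Gamma^\tau=\mathrm{Id}-\nabla^2a^\tau.$$
These are the objects of Section 3 for $\varrho=\beta+\rho_\sigma$. Define
$$V^\beta(t)=\int_{\lambda(t)^2}^{R^2}\int\nabla a^\tau\cdot j_\sigma\,dx\,\frac{d\tau}\tau,\qquad\overline\Gamma=\int_{\lambda(t)^2}^{R^2}e^{\sigma\Delta}\Gamma^\tau\,\frac{d\tau}\tau,\qquad L=\log\frac{R^2}{\lambda(t)^2}.$$

The fields $j$ and $\nabla\rho$ are continuous in time with values in $L^{2q/(q+2)}$, and $1<2q/(q+2)<2$. Likewise $S$ and $\Pi$ are continuous in $L^1$, and $\rho$ is continuous in $L^{q/2}$. By (2.1), $j_\sigma,\nabla\rho_\sigma\in C^1_tH^k$ and $\rho_\sigma\in C_t^1W^{k,\infty}$ for every $k$, locally uniformly in $\sigma>0$. Thus $V^\beta$ is Lipschitz, and the computations below are justified.

**Lemma 4.1.** For almost every $t$,
$$\dot V^\beta\le-2sPL+\int\Pi\operatorname{tr}\overline\Gamma-\eta\int\overline\Gamma:S+Cg\log\frac1\delta, \tag{4.1}$$
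$$|\dot V^\beta|\lesssim g\big(1+L+\|\operatorname{tr}\overline\Gamma\|_\infty\big). \tag{4.2}$$

*Proof.* For fixed $\tau$, (2.1) and (2.2) give
$$\frac d{dt}\int\nabla a^\tau\cdot j_\sigma=8E-2sP+\int\Pi_\sigma\operatorname{tr}\Gamma^\tau-\int\Gamma^\tau:S_\sigma+X^\tau,$$
where
$$X^\tau=\int j_\sigma\cdot\nabla\partial_ta^\tau+\int\nabla\rho_\sigma\cdot\nabla\Delta a^\tau.$$
Since $\partial_ta^\tau=2\tau\operatorname{div}j_{\sigma+\tau}/(\beta+\rho_{\sigma+\tau})$, the two terms of $X^\tau$ are cases (i) and (ii) of Lemma 3.1.

The function
$$\mathcal K(\sigma)=\int\frac{|j_\sigma|^2+|\nabla\rho_\sigma|^2}{\beta+\rho_\sigma}$$
is nonincreasing, and it lies in $[0,4g]$ by (2.3). From (3.2) and (2.3),
$$X^\tau\le(1-\eta)\int\Gamma^\tau:S_\sigma+C\big[\mathcal K(\delta\tau)-\mathcal K((2+\delta)\tau)\big],\qquad|X^\tau|\lesssim g+\int\Gamma^\tau:S_\sigma.$$
The integral of the bracket over $(0,\infty)$ against $d\tau/\tau$ is at most $4g\log\frac{2+\delta}\delta$.

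By (3.1), $|\int\nabla a^\tau\cdot j_\sigma|\lesssim\tau g$. Since $\lambda^2$ is $1$-Lipschitz, differentiating the lower limit in $V^\beta$ contributes $O(g)$. Finally, $|E|L\lesssim g$ and $P\sim g$ by (2.5). Integrating in $\tau$ gives both claims. ∎

**Lemma 4.2.** For $0<\tau_1\le\tau_2$ and every $x$,
$$\int_{\tau_1}^{\tau_2}\big(e^{\sigma\Delta}\operatorname{tr}\Gamma^\tau\big)(x)\,\frac{d\tau}\tau\le d\log\frac{\tau_2}{\tau_1}+\frac2{1+2\delta}\log\frac{\beta+\|\rho_{\tau_2}\|_\infty}{\beta+\rho_{(1+\delta)\tau_1}(x)}+C.$$

*Proof.* Let $h(\tau)=\log(\beta+\rho_{(1+\delta)\tau})$ and $H(\tau)=e^{\delta\tau\Delta}h(\tau)$. Then
$$\operatorname{tr}\Gamma^\tau=d+2\tau\Delta h,\qquad\partial_\tau h=(1+\delta)(\Delta h+|\nabla h|^2).$$
Hence $\partial_\tau H\ge(1+2\delta)e^{\sigma\Delta}\Delta h$, and so
$$e^{\sigma\Delta}\operatorname{tr}\Gamma^\tau\le d+\frac{2\tau}{1+2\delta}\,\partial_\tau H.$$
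Integrate against $d\tau/\tau$. At the upper limit, $H(\tau_2)\le\log(\beta+\|\rho_{\tau_2}\|_\infty)$. At the lower limit, $H(\tau_1)\ge h(\tau_1)-d\delta/2$, because $\Delta h\ge-d/(2\tau)$. ∎

**Lemma 4.3.** There is $\omega\in[M^{-C},1/2]$, depending only on $d,p,M$, with the following property. Let $0<\varepsilon\le\varepsilon_0$, $\beta=\varepsilon R^{-4/p}$ and $\Lambda=\log(\varepsilon_0/\varepsilon)$. At almost every time at which $\theta(t,R)^2\le\varepsilon$,
$$\dot V^\beta\le-cg(\omega L+\Lambda)+Cg\Big(\delta L+\log\frac M\delta\Big). \tag{4.3}$$

*Proof.* We estimate the right side of (4.1) at a fixed time. Rescale so that $\lambda=1$. Then
$$g\sim P\sim1,\qquad\|\rho_{R^2}\|_\infty\le\beta,\qquad\log\beta=\log\varepsilon_0-\Lambda-\tfrac2pL.$$
Let $m(x)=\int_{B(x,1)}|u|$, so that $\rho_{1+\delta}\gtrsim m^2$. Put $Y=\int\overline\Gamma:S$. We bound $\int\Pi\operatorname{tr}\overline\Gamma$ in two ways.

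**First bound.** Lemma 4.2 on $[1,R^2]$, together with $d-4/p=2s$, gives
$$\operatorname{tr}\overline\Gamma\le(2s+C\delta)L-\Lambda+C\log M+4\log_+(1/m).$$
By Lemma 2.2(a),
$$\int\Pi\log_+(1/m)\lesssim\int_0^1\min(1,M^q\kappa^\nu)\,\frac{d\kappa}\kappa\lesssim\log M.$$
Therefore
$$\int\Pi\operatorname{tr}\overline\Gamma\le P(2sL-\Lambda)+C\delta L+C\log M. \tag{4.4}$$

**Second bound.** Lemma 4.2 also gives $\operatorname{tr}\overline\Gamma\le dL+C$ everywhere. By Lemma 2.2(a), we can fix $\kappa=M^{-C}$ so that $\int_{\{m\le\kappa\}}\Pi\le sP/(2d)$. Then
$$\int_{\{m\le\kappa\}}\Pi\operatorname{tr}\overline\Gamma\le\tfrac s2PL+C. \tag{4.5}$$

Now suppose $m(x_0)>\kappa$. For a parameter $\tau_*\ge1/\delta$, split $\overline\Gamma=\Gamma'+\Gamma''$ into the contributions of $\tau\le\tau_*$ and $\tau>\tau_*$. Both parts are nonnegative. Apply Lemma 4.2 on $[1,\min(\tau_*,R^2)]$. Since $\rho_\tau\le\varepsilon_0$ for $\tau\ge1$ and $\rho_{1+\delta}(x_0)\gtrsim\kappa^2$, we get
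$$\operatorname{tr}\Gamma'(x_0)\lesssim\log(M\tau_*).$$

For $\tau>\tau_*$ we have $\sigma\ge1$, so (3.1) gives
$$|\Gamma^\tau|\lesssim1+\log(1+\varepsilon_0/\beta)\lesssim1+L+\Lambda.$$
Since $\|\nabla G_\sigma\|_1\lesssim\sigma^{-1/2}$, it follows that
$$\|\nabla\Gamma''\|_\infty\lesssim(\delta\tau_*)^{-1/2}(1+L+\Lambda).$$
Lemma 2.2(b) says that $\int_{B(x_0,r_\kappa)}S\ge c\kappa^2r_\kappa^{-1}\mathrm{Id}$. Hence
$$Y\ge\int_{B(x_0,r_\kappa)}\Gamma'':S\ge\frac{c\kappa^2}{r_\kappa}\operatorname{tr}\Gamma''(x_0)-\frac{Cr_\kappa}{(\delta\tau_*)^{1/2}}(1+L+\Lambda).$$
Choosing $\tau_*=M^C/\delta$ with $C$ large, we obtain
$$\operatorname{tr}\overline\Gamma(x_0)\le C_2r_\kappa\kappa^{-2}Y+\tfrac s2(L+\Lambda)+C\log(M/\delta).$$

Set $\omega=c\kappa^2/r_\kappa$, with $c$ so small that $\omega\le1/2$ and $C_2r_\kappa\kappa^{-2}P\le\eta/\omega$. This choice does not depend on $\delta$, $\varepsilon$, $R$ or $t$. Integrate the last bound against $\Pi$ over $\{m>\kappa\}$ and add (4.5):
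$$\int\Pi\operatorname{tr}\overline\Gamma\le\frac\eta\omega Y+P\big(sL+\tfrac12\Lambda\big)+C\log\frac M\delta. \tag{4.6}$$

**Combination.** Adding $1-\omega$ times (4.4) to $\omega$ times (4.6) gives
$$-2sPL+\int\Pi\operatorname{tr}\overline\Gamma-\eta Y\le-P\big(s\omega L+\tfrac14\Lambda\big)+C\delta L+C\log\frac M\delta.$$
With (4.1), this proves (4.3). ∎

For an interval $I$, let $3I$ be the concentric interval of three times the length.

**Proposition 4.4.** There are $A,A'\ge1$, depending only on $d$ and $p$, such that the following holds with $N=\exp(M^A)$. Let $R\le R_*$ and $3I\subset[0,T]$. Assume that either

(a) $\lambda\le R/N$ on $3I$, or

(b) $\lambda\le R$ and $\theta(\cdot,R)\le M^{-A}$ on $3I$.

Then
$$\int_Ig^{1/2}\,dt\le M^{A'}R^{1+s}.$$
Moreover, $A$ can be chosen so that $\theta(t,\lambda(t))>M^{-A}$ whenever $\lambda(t)\le R_*$.

*Proof.* The last assertion holds for all large $A$ by Lemma 2.3(c). Take $\varepsilon=\varepsilon_0$ in case (a) and $\varepsilon=M^{-2A}$ in case (b). Put $\beta=\varepsilon R^{-4/p}$. In both cases Lemma 4.3 applies on $3I$.

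**Step 1: a correction at low density.** Fix an integer $n\ge0$ with $2n+3>q/2$. When $d\ge3$ one can take $n=0$, and no correction is needed. Let $c_1,\dots,c_n$ solve the Vandermonde system
$$\sum_{l=1}^nc_l\,l^i=-\delta^i\qquad(1\le i\le n).$$
Then $|c_l|\lesssim\delta$. Put $\beta_l=\delta\beta/l$ and
$$V=V^\beta+\sum_{l=1}^nc_lV^{\beta_l},\qquad\Theta(r)=\log(\beta+r)+\sum_{l=1}^nc_l\log(\beta_l+r).$$
With $y=r/(\delta\beta)$,
$$r\Theta'(r)=\frac{\delta y}{1+\delta y}+\sum_lc_l\frac{ly}{1+ly}.$$
The Taylor coefficients in $y$ of orders $1,\dots,n$ vanish, so
$$|r\Theta'(r)|\lesssim\min\big(1,r/(\delta\beta)\big)^{n+1}. \tag{4.7}$$

**Step 2: monotonicity.** We have $\|\rho_{R^2}\|_\infty\le\beta$. So Lemma 4.2 and (4.2), applied with $\beta_l$ in place of $\beta$, give
$$|\dot V^{\beta_l}|\lesssim g\big(L+\log(1/\delta)\big).$$
As $|c_l|\lesssim\delta$, the function $V$ also satisfies (4.3). Now fix $\delta$ to be a small constant multiple of $\omega$. Then
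$$\dot V\le-g\big(M^{-C}L+c\Lambda-C\log M\big),$$
with constants independent of $A$. In case (a), $L\ge2M^A$. In case (b), $\Lambda\ge2A\log M$. Both $L$ and $\Lambda$ are always nonnegative. So for $A$ large,
$$\dot V\le-g\quad\text{a.e. on }3I. \tag{4.8}$$

**Step 3: the size of $V$.** Write $F=\rho_{\sigma+\tau}$. Then $V=\int_{\lambda^2}^{R^2}\mathcal V(\tau)\,d\tau/\tau$, where
$$\mathcal V(\tau)=-2\tau\int\Theta'(F)\nabla F\cdot j_\sigma\,dx.$$
Cauchy–Schwarz and comparison of Gaussians give $|\nabla F|^2\lesssim\tau^{-1}F\rho_{\sigma+2\tau}$ and $F\lesssim\rho_{\sigma+2\tau}$. By (2.3), $|j_\sigma|^2\le\rho_\sigma\operatorname{tr}S_\sigma$. With (4.7), these yield
$$\mathcal V(\tau)^2\lesssim\tau g\int\frac{\rho_\sigma}F\,\Psi(\rho_{\sigma+2\tau})\,dx,\qquad\Psi(r)=r\min\big(1,r/(\delta\beta)\big)^{2n+2}.$$

On a cube $Q$ of side $\sqrt\tau$, we have $\int_Q\rho_\sigma/F\lesssim|Q|$ and $\sup_Q\rho_{\sigma+2\tau}\lesssim\inf_Q\rho_{\sigma+3\tau}$. So the last integral is at most $C\int\Psi(\rho_{\sigma+3\tau})$.

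The bound $\int_\Omega\rho\le M^2|\Omega|^{1-2/q}$ is preserved by the heat flow. Hence $|\{\rho_{\sigma+3\tau}>r\}|\le(M^2/r)^{q/2}$. Since $1<q/2<2n+3$,
$$\int\Psi(\rho_{\sigma+3\tau})\lesssim M^q(\delta\beta)^{1-q/2}=M^q(\delta\varepsilon)^{1-q/2}R^{2s}.$$
Integrating in $\tau$, we get, for a suitable $A'$,
$$|V|\le Dg^{1/2},\qquad D=\tfrac12M^{A'}R^{1+s}. \tag{4.9}$$

**Step 4: the Riccati argument.** By (4.8) and (4.9), $V$ is decreasing and $\dot V\le-V^2/D^2$ on $3I$. Let $I=[t_1,t_2]$.

If $V(t_1)>0$, then $V>0$ and $(1/V)'\ge D^{-2}$ on the left third of $3I$. Hence $V(t_1)\le D^2/|I|$. In the same way, the right third gives $V(t_2)\ge-D^2/|I|$. By (4.8), $\int_Ig\le2D^2/|I|$. Cauchy–Schwarz then gives $\int_Ig^{1/2}\le\sqrt2D$. ∎

## 5. Self-similarity and conservation of mass

We use the Whitney decomposition of an interval $I$. It consists of the middle third and, on each side, adjacent intervals of lengths $2^{-i}|I|/3$, $i\ge1$, accumulating at the endpoint. Each piece $I'$ satisfies $3I'\subset I$.

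The first proposition says that the critical bound forces the self-similar rate on average.

**Proposition 5.1.** If $I\subset[0,T]$, $|I|=\ell^2$ and $2N\ell\le R_*$, then
$$\int_Ig^{1/2}\,dt\lesssim M^{A'}(N\ell)^{1+s}.$$

*Proof.* By summing over the Whitney decomposition, we may assume $3I\subset[0,T]$. If $\lambda\ge\ell$ on $I$, then $g^{1/2}\lesssim\ell^{s-1}$ there and the claim follows. Otherwise $\lambda\le2\ell$ on $3I$, because $\lambda^2$ is $1$-Lipschitz. Apply Proposition 4.4(a) with $R=2N\ell$. ∎

The second proposition uses local conservation of mass to show that concentration leaves a self-similar amount of mass at every intermediate scale.

**Proposition 5.2.** There is $K\in[1,M^C]$ such that, with $\vartheta=M^{-A}K^{-s}$,
$$\theta(T,KR)\ge\vartheta/2\qquad\text{whenever }\lambda(T)<R\le R_*.$$

*Proof.* Let $K\ge1$, and suppose that $\theta(T,KR)<\vartheta/2$ for some such $R$. Let $I=[t_0,T]$ be the largest interval ending at $T$ on which $\lambda\le R$ and $\theta(\cdot,KR)\le\vartheta$. By Lemma 2.3(a), $\theta(\cdot,R)\le M^{-A}$ on $I$.

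The last assertion of Proposition 4.4 excludes $\lambda(t_0)=R$. Also $t_0>0$, since $\lambda(0)>R_*$. By maximality and continuity, $\theta(t_0,KR)=\vartheta$. Lemma 2.3(b) then gives
$$\int_Ig^{1/2}\,dt\gtrsim\vartheta(KR)^{1+s}=KM^{-A}R^{1+s}. \tag{5.1}$$

We now bound this integral from above. By Proposition 4.4(b), each Whitney piece of $I$ contributes at most $M^{A'}R^{1+s}$. By (2.5), $g^{1/2}\gtrsim R^{s-1}$ on $I$. Applying both facts to the middle third gives $|I|\lesssim M^{A'}R^2$.

Consequently the number of pieces longer than $(R/2N)^2$ is at most $C\log(M^{A'}N^2)\lesssim M^A$. The remaining pieces satisfy the hypothesis of Proposition 5.1. Their bounds form a geometric series with sum $O(M^{A'}R^{1+s})$. Therefore
$$\int_Ig^{1/2}\,dt\lesssim M^{A+A'}R^{1+s}.$$
This contradicts (5.1) if $K=CM^{2A+A'}$ with $C$ large. ∎

**Proof of Theorem 1.1.** If $\lambda(T)<R_*$, then Proposition 5.2 and Lemma 2.3(d) give
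$$\Big(\frac\vartheta2\Big)^q\log\frac{R_*}{\lambda(T)}\le\int_0^\infty\theta(T,R)^q\,\frac{dR}R\lesssim\|u(T)\|_q^q.$$
Recall that $\vartheta\ge M^{-C}$ and $R_*=c_*\lambda(0)$. So, whether or not $\lambda(T)<R_*$,
$$\lambda(0)/\lambda(T)\lesssim\exp\big(M^C\|u(T)\|_q^q\big).$$
Lemma 2.1 now gives
$$g(T)\lesssim\exp\big(M^C\|u(T)\|_q^q\big)\big(g(0)+|E|\big).$$
Finally, Lemma 2.2(a), applied after rescaling to $g(0)=1$, gives $|E|\le M^Cg(0)$. ∎

**Proof of Corollary 1.2.** Part 1 follows from Theorem 1.1 and the continuation criterion.

Suppose $T_*<\infty$. Then $g(t)\to\infty$, so (2.4) gives $g(t)\gtrsim(T_*-t)^{-(1-s)}$ for $t$ near $T_*$. Put $M(t)=2+\sup_{[0,t]}\|u\|_{q,\infty}$. Theorem 1.1 on $[0,t]$ yields, for $t$ near $T_*$,
$$c\,|\log(T_*-t)|\le\alpha\log M(t)+M(t)^\alpha\|u(t)\|_q^q.$$
Since $\|u\|_{q,\infty}\le\|u\|_q$, part 2 follows for any $\gamma<1/(\alpha+q)$.

If $M(t)$ is bounded, the same inequality gives the lower bound in part 3. For the upper bound, apply Proposition 5.1 to $[t,T]$ and let $T\uparrow T_*$. This is allowed for $t$ near $T_*$, because $R_*\sim(g(0)+|E|)^{-1/(2-2s)}$ uniformly in $T$. ∎
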